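\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cJ{{\mathcal J}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}


\title{Projections along families of curves in $\bbR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp almost everywhere lower bound for the Hausdorff dimension of the images of a Borel set under a smooth family of submersions $\bbR^n\to\bbR^{n-1}$, subject only to a constant rank condition. The bound depends on nothing but the growth vector of the vector fields tangent to the fibers. The estimate behind it also proves the Kakeya set conjecture in $\bbR^n$ for lines drawn from any smooth $n$-parameter family.
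\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $n\ge2$ and let $\Theta\subset\bbR^m$ and $U\subset\bbR^n$ be open, with $\Theta$ connected. Consider submersions $\pi_\theta:U\to\bbR^{n-1}$, $\theta\in\Theta$, such that $\pi_\theta(x)$ is $C^\infty$ in $(\theta,x)$. The fibers of $\pi_\theta$ are curves, and we fix a smooth nonvanishing field $V(\theta,x)\in\bbR^n$ tangent to them. Given a Borel set $A\subset U$ of Hausdorff dimension $\dim(A)=\alpha$, one would like to know how small $\pi_\theta(A)$ can be for typical $\theta$, and in particular whether
\begin{equation}\label{marstrand}
\dim\big(\pi_\theta(A)\big)=\min\{\alpha,n-1\}\quad\text{for almost all }\theta .
\end{equation}

The basic example is the family of orthogonal projections of $\bbR^3$ onto the planes $\gamma(\theta)^\perp$, where $\gamma,\gamma',\gamma''$ span $\bbR^3$. Here \eqref{marstrand} was conjectured by F\"assler and Orponen \cite{FO}. By means of a Fourier restriction estimate, D. Oberlin and R. Oberlin \cite{OO} obtained the lower bounds $3\alpha/4$ for $1\le\alpha\le2$ and $\alpha-1/2$ for $2\le\alpha\le5/2$. After further progress in \cite{OV} and \cite{H}, decoupling was used to prove

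(a) the conjecture itself, by Gan, Guo, Guth, Harris, Maldague, and Wang \cite{G6}, and

(b) its analog for orthogonal projections in $\bbR^n$, by Gan, Guo, and Wang \cite{GGW}.

\noindent (See \cite{CSWZ}, \cite{JO}, and \cite{L} for later work on linear families.) Much less is known when the $\pi_\theta$ are nonlinear. The transversality condition of Peres and Schlag \cite{PS} forces $m\ge n-1$, and Zahl's theorem \cite{Z} on one-parameter families concerns real-valued maps. The other results of which we are aware treat particular families, such as the vertical projections of the Heisenberg group \cite{FO2} or the translates of a fixed curve \cite{HKLO}. We will treat the general case.

Let $\cD_j(\theta,x)\subset\bbR^n$ be spanned by the values at $x$ of the Lie brackets of length at most $j$ formed from $V(\theta,\cdot)$ and its $\theta$-derivatives of all orders. These spaces do not depend on the choice of $V$. Call the family {\it regular} if each $\dim\cD_j$ is constant on $\Theta\times U$, and {\it nondegenerate} if $\cD_1=\bbR^n$ everywhere. By semicontinuity of rank, every family is regular near each point of a dense open set. For a regular family put
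\[
w_i=\inf\{j:\dim\cD_j\ge i\},\quad 1\le i\le n,
\]
so that $1=w_1\le\dots\le w_n\le\infty$. With $\alpha_i=\min\{1,(\alpha-i+1)_+\}$ define
\begin{equation}\label{S}
S(\alpha)=\inf_{0<r\le1}\Big(\sum_{i=1}^n\alpha_ie_i+\sum_{i=2}^n(1-e_i)\Big),\quad e_i=\min\{w_ir,1\}.
\end{equation}

\begin{theorem}\label{projection}
Let the family $\{\pi_\theta\}$ be regular. If $A\subset U$ is Borel and $\dim(A)=\alpha$, then
\begin{equation}\label{lower}
\dim\big(\pi_\theta(A)\big)\ge S(\alpha)\quad\text{for almost all }\theta\in\Theta .
\end{equation}
This is sharp: for $0<\alpha<n$ there is a compact $A\subset U$ with $\dim(A)\ge\alpha$ and $\dim(\pi_\theta(A))\le S(\alpha)$ for every $\theta\in\Theta$.
\end{theorem}

\noindent If every $w_i$ is $1$ then $S(\alpha)=\min\{\alpha,n-1\}$. If $w_n\ge2$ then $r=1/2$ gives $S(n-1)\le n-3/2$. So {\it a regular family satisfies \eqref{marstrand} for all Borel sets if and only if it is nondegenerate}. As a degenerate example, the vertical projections of the Heisenberg group have $w=(1,1,2)$. For them the sharp bound in terms of Euclidean dimension is $\alpha$, $(\alpha+1)/2$, $\alpha-1/2$, and $2$ on the intervals $[0,1]$, $[1,2]$, $[2,5/2]$, and $[5/2,3]$.

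Our second result concerns the Kakeya problem.

\begin{theorem}\label{kakeya}
Let $x\mapsto\ell_x$ be a smooth family of lines in $\bbR^n$, indexed by an open subset of $\bbR^n$. Suppose that, for a set of directions of positive measure, $K\subset\bbR^n$ contains a segment of some $\ell_x$ having that direction. Then $\dim(K)=n$.
\end{theorem}

\noindent For the $SL_2$ lines in $\bbR^3$ this is due to F\"assler and Orponen \cite{FO3} and to Katz, Wu, and Zahl \cite{KWZ}, and the whole case $n=3$ is contained in the theorem of Wang and Zahl \cite{WZ}. Theorem \ref{kakeya} holds for every $n$ and involves no curvature hypothesis.

Both theorems come from a single estimate, which we state in a normal form. Put $d=m+n-1$, write points of $\bbR^{d+1}$ as $z=(\theta,x)=(\theta,y,a)$ with $y\in\bbR^{n-1}$, and call $a$ the {\it height} of $z$. Let
\begin{equation}\label{normal}
V=\partial_a+F(z)\cdot\partial_y,\qquad F\in C_c^\infty(\bbR^{d+1};\bbR^{n-1}),
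\end{equation}
and define $\Pi(z)\in\bbR^d$ by $e^{-aV}z=(\Pi(z),0)$. The map $z\mapsto(\Pi(z),a)$ is bi-Lipschitz.

Vector fields $Z_1,\dots,Z_q$ which span at each point define a metric, in which a path with $\zeta'=\sum c_iZ_i(\zeta)$ costs $\int|c|$. Fix $0<\kappa<1$ and let $N=\lfloor1/\kappa\rfloor+1$. Give the {\it letters} $\partial_{\theta_i}$, $V$, $\partial_{y_i}$ the weights $\sigma$, $\rho$, $\tau$. For a word $I=(X_1,\dots,X_p)$ in these letters put $X_I=[X_1,[X_2,\dots,X_p]]$, and let $Z_I$ be $X_I$ times the product of the weights of its letters. We write $B(z;\sigma,\rho,\tau)$ for the unit ball about $z$ in the metric defined by $\{Z_I:|I|\le N\}$. Finally, $|\cdot|$ is Lebesgue measure and $|\cdot|_\delta$ counts the dyadic $\delta$-cubes which meet a set.

\begin{theorem}\label{main}
For $0<\kappa,\epsilon<1$ there is $\eta>0$ such that the following holds for all sufficiently small dyadic $\delta$. Let $\mu$ be a Borel measure of mass at most $1$ on $[0,1)^n$, and let $\nu$ be the product of Lebesgue measure on $[0,1)^m$ with $\mu$. Suppose that
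\begin{equation}\label{hyp}
\nu(B)\le M\,|B|/\rho\quad\text{for all }B=B(z;\delta^\kappa,\rho,\delta),\ \ \delta\le\rho\le\delta^\kappa .
\end{equation}
Then every Borel set $G\subset[0,1)^{d+1}$ with $\nu(G)\ge\delta^\eta$ satisfies
\[
\delta^d\,|\Pi(G)|_\delta\ge\delta^{\kappa+\epsilon}/M .
\]
\end{theorem}

\noindent No condition is placed on $F$. Since $|\Pi(B)|\approx|B|/\rho$, the theorem says that it is essentially enough to test the inequality $\nu(G)\lesssim M|\Pi(G)|$ on balls. The geometry of these balls is described by a theorem of Nagel, Stein, and Wainger \cite{NSW}, which we use in the uniform version due to Street \cite[\S4]{St}:

\begin{theorem}\label{NSW}
Let $Z_1,\dots,Z_q$ be smooth vector fields which span $\bbR^D$ at each point of an open set $O$ and satisfy $[Z_i,Z_j]=\sum_kc_{ij}^kZ_k$. Let $\Lambda(z)=\max|\det(Z_{i_1}(z),\dots,Z_{i_D}(z))|$. If the unit ball about $z$ has compact closure in $O$, then there is a diffeomorphism $\Phi$ from the Euclidean unit ball onto an open subset of it, with $\Phi(0)=z$ and $|\det D\Phi|\approx\Lambda(z)$. The fields $\Phi^*Z_i$ are bounded in every $C^k$, and at each point some $D$ of them have determinant $\gtrsim1$ in absolute value. The constants depend only on $q$, $D$, and bounds for the $C^k(O)$ norms of the $Z_i$ and the $c_{ij}^k$.
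\end{theorem}

\noindent The charts $\Phi$ are uniformly bi-Lipschitz near $0$. Chaining them shows that a ball of any fixed radius about $z$ has measure $\approx\Lambda(z)$, that $\Lambda\approx\Lambda(z)$ on it, and that it is covered by $O(1)$ balls of any other fixed radius. All this applies uniformly to the $Z_I$ if $\sigma,\rho,\tau\le1$ and $\max\{\sigma,\rho\}^N\le\tau$. Indeed, by the Jacobi identity $[Z_I,Z_{I'}]$ is an integer combination of fields $Z_{I''}$ with $|I''|=|I|+|I'|$. Brackets of two or more letters have only $y$-components, so when $|I''|>N$ the field $Z_{I''}$ is a combination of the $\tau\partial_{y_i}$ with uniformly smooth coefficients.

The proof of Theorem \ref{main} uses no Fourier analysis. It moves alternately in the parameters and along the fibers, as in Christ's method of refinements \cite{C} and the work of Tao and Wright \cite{TW}, from which we also take the idea of testing on such balls. Used directly, that method loses a power of the density of the set in its fibers, which is fatal here. We avoid the loss by applying it to many short ranges of scales. In each range the position of a point in its fiber matters only to a fixed low precision, and the total cost of prescribing that position telescopes. The scale along the fibers is chosen by a version of Wolff's two-ends reduction \cite{W}. We do not address positive measure of the projections, or fibers of higher dimension.

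We deduce Theorems \ref{projection} and \ref{kakeya} from Theorem \ref{main} in \S2. Theorem \ref{main} is proved in \S3, apart from an estimate for compositions of flows which is left to \S4.

\section{Proofs of Theorems \ref{projection} and \ref{kakeya}}

Every family has the form \eqref{normal} near a given point $(\theta_0,x_0)$. To see this, choose linear coordinates with $V(\theta_0,x_0)=\partial_a$, translate and dilate so that a small neighborhood of $(\theta_0,x_0)$ becomes the unit cube, divide $V$ by its last component, and cut off $F$ outside a large neighborhood of the cube. On the cube we then have
\begin{equation}\label{Xi}
\big(\theta,\pi_\theta(x)\big)=\Xi\big(\Pi(\theta,x)\big),\qquad\Xi(\theta,y)=\big(\theta,\pi_\theta(y,0)\big),
\end{equation}
and $\Xi$ is bi-Lipschitz.

We also record a simple fact. If $\sigma,\rho\ge\delta$, then for the weights $(\sigma,\rho,\delta)$
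\begin{equation}\label{tube}
|\Pi(z)-\Pi(z')|\lesssim\delta\ \text{ and }\ |a-a'|\lesssim\rho\quad\text{imply}\quad\dist(z,z')\lesssim1 ,
\end{equation}
as one sees by following $V$ from $z$ to the height $a'$. So if $B'$ is a ball of bounded radius about $z$, each $\delta$-cube meeting $\Pi(B')$ has above it a set of measure $\approx\rho\delta^d$ lying in a bounded dilate of $B'$. Therefore
\begin{equation}\label{shadow}
\delta^d\,|\Pi(B')|_\delta\lesssim|B(z;\sigma,\rho,\delta)|/\rho .
\end{equation}

\subsection*{The lower bound}
The function $S$ is continuous. By Frostman's lemma and localization we may therefore work in the normal form, with a probability measure $\mu$ on $A\cap[0,1)^n$ which gives mass $\lesssim t^\alpha$ to Euclidean balls of radius $t$, where $\alpha>0$. We fix $s<S(\alpha)$ and show that $\dim(\pi_\theta(A))\ge s$ for almost all $\theta\in[0,1)^m$.

There is $C_0$, depending only on the family, such that for small $\kappa$, for $z$ near the unit cube, and for $\tau\le\rho$,
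\begin{equation}\label{volume}
\sigma^{C_0}\prod_{i=1}^n\max\{\rho^{w_i},\tau\}\lesssim\Lambda(z;\sigma,\rho,\tau)\lesssim\prod_{i=1}^n\max\{\rho^{w_i},\tau\}.
\end{equation}
To check this, note that $\cD_j$ is spanned by the $X_I$ for which $I$ has no letter $\partial_{y_i}$ and has between $1$ and $j$ letters $V$. A nonzero determinant must use the $m$ fields $\sigma\partial_{\theta_i}$. List its other $n$ words by increasing number of $V$'s, putting those which contain some $\partial_{y_i}$ last. By linear independence the $i$th word either has at least $w_i$ letters $V$ or has weight at most $\tau$. This gives the upper bound. For the lower bound let $j\le n$ be largest with $\rho^j\ge\tau$. (Finite $w_i$ are at most $n$.) Take a basis of $\cD_j$ which begins with $V$ and whose $i$th member is an $X_I$ as above with $w_i$ letters $V$, and complete it with some of the $\partial_{y_i}$. By compactness this can be done with words of bounded length and with determinant $\gtrsim1$.

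Now let $B=B(z;\delta^\kappa,\rho,\delta)$ meet the unit cube, with $\rho=\delta^r$. Put $\tau=\delta^{e_k}$, where $k=\lceil\alpha\rceil$. The $\tau$-neighborhood of $B$ in the $x$ variables lies in a bounded dilate of $B(z;\delta^\kappa,\rho,\tau)$. So \eqref{volume} gives
\[
\nu(B)\lesssim\tau^{\alpha-n}\prod_{i=1}^n\max\{\rho^{w_i},\tau\}=\delta^{\sum\alpha_ie_i},\qquad
|B|/\rho\gtrsim\delta^{C_0\kappa+\sum_{i\ge2}e_i}.
\]
Thus \eqref{hyp} holds with $M\approx\delta^{S(\alpha)-(n-1)-C_0\kappa}$. Let
\[
G_\delta=\big\{(\theta,x)\in[0,1)^{d+1}:\ \mu\{x':|\pi_\theta(x')-\pi_\theta(x)|\le\delta\}\ge\delta^s\big\}.
\]
As $\theta$ ranges over a $\delta$-cube, $\pi_\theta$ changes by $O(\delta)$. Hence $|\Pi(G_\delta)|_\delta\lesssim\delta^{-m-s}$. Take $\epsilon=\kappa$ so small that $(C_0+2)\kappa<S(\alpha)-s$. Then Theorem \ref{main} forces $\nu(G_\delta)<\delta^\eta$ for small dyadic $\delta$. By the Borel--Cantelli lemma, for almost all $\theta$ the measure $\pi_\theta(\mu)$ has lower local dimension at least $s$ almost everywhere. This proves \eqref{lower}.

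\subsection*{Sharpness}
The fields spanning $\cD_j$ have constant rank and their span is closed under $\partial_\theta$, so $\cD_j$ does not depend on $\theta$. Near a point of $U$ choose a smooth frame $U_1,\dots,U_n$ such that $\{U_i:w_i\le j\}$ spans $\cD_j$ for each $j$. Fix $r\in(0,1]$ and put $\varphi=\sum\alpha_ie_i$. For small $\delta$ let $\lambda_x$ be the distribution of $\exp(\sum t_iU_i)x$ when the $t_i$ are independent and uniform in $[0,\delta^{e_i}]$. We need two properties of $\lambda_x$.

First, $\lambda_x$ is a bi-Lipschitz image of the uniform measure on a box. It gives a Euclidean ball of radius $t$ mass
\[
\lesssim\prod_{i=1}^n\min\{1,t\delta^{-e_i}\}\le\delta^{-\varphi}\,t^\alpha\min\{1,t/\delta\}^{n-\alpha}.
\]
So its $\alpha$-energy satisfies $I_\alpha(\lambda_x)\lesssim\delta^{-\varphi}\log(1/\delta)$.

Second, the expansion of $[U_i,U_j]$ involves $U_k$ only if $w_k\le w_i+w_j$, and then $e_k\le e_i+e_j$. Hence Theorem \ref{NSW} applies uniformly to the fields $\delta^{e_i}U_i$, and their balls of bounded radius have measure $\approx\delta^{\sum e_i}$. Let $T_x$ be the $\delta$-neighborhood of the support of $\lambda_x$. It lies in such a ball. For each $\theta$ the field $\delta^rV(\theta,\cdot)$ is a bounded combination of the $\delta^{e_i}U_i$, so the argument for \eqref{shadow} gives
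\begin{equation}\label{piece}
|\pi_\theta(T_x)|_\delta\le C_\theta\,\delta^{-\sum_{i\ge2}(1-e_i)},
\end{equation}
with $C_\theta$ independent of $r$.

Let $r_k$ be a minimizing sequence in \eqref{S} and let $\mu_0$ be normalized Lebesgue measure on a small ball. Given $\mu_{k-1}$, take $r=r_k$ and a very small $\delta=\delta_k$. Let $\mu_k$ be the average of $M_k=\lceil\delta^{-\varphi-1/k}\rceil$ measures $\lambda_x$, the points $x$ being drawn independently from $\mu_{k-1}$. The expectation of $I_\alpha(\mu_k)$ is at most
\[
I_\alpha\Big(\int\lambda_x\,d\mu_{k-1}(x)\Big)+M_k^{-1}\sup_xI_\alpha(\lambda_x).
\]
The measure in the first term is an average of images of $\mu_{k-1}$ under maps which tend to the identity in $C^1$ as $\delta\to0$, and $I_\alpha$ is convex. So we can arrange that $I_\alpha(\mu_k)\le I_\alpha(\mu_{k-1})+2^{-k}$. If the $\delta_k$ decrease fast enough, a weak limit point of the $\mu_k$ has finite $\alpha$-energy, and its support $A$ lies within $\delta_k$ of the support of $\mu_k$ for every $k$. Then $\dim(A)\ge\alpha$, while \eqref{piece} and the choice of $M_k$ give $\dim(\pi_\theta(A))\le S(\alpha)$. Theorem \ref{projection} is proved.

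\subsection*{Proof of Theorem \ref{kakeya}}
We will use a theorem of Katz and Rogers \cite[Theorem 1.1]{KR}. Let $\Sigma\subset\bbR^n$ be semialgebraic of bounded complexity, let $\lambda\ge\delta$, and consider unit $\delta$-tubes $T$ with $\delta$-separated directions. Then for each $\epsilon>0$
\begin{equation}\label{KR}
\#\{T:|T\cap\Sigma|\ge\lambda|T|\}\lesssim|\Sigma|\,\delta^{1-n-\epsilon}\lambda^{-n}.
\end{equation}

After discarding a null set of directions we may parametrize $\ell_x$ by $P(\theta,x)=(\theta,\pi_\theta(x))$, where $\pi_\theta(x)=b(x)+\theta v(x)$. By Sard's theorem we may also assume that $v$ is a submersion. For each $x$, the map $\pi_\theta$ is then a submersion at $x$ for all but finitely many $\theta$. A countable decomposition now gives an interval $I$ and a set $X$ such that $v(X)$ has positive outer measure, $P(I\times X)\subset K$, and $I\times X$ lies in the unit cube of a normal form. Here $m=1$ and $d=n$.

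Suppose that $\dim(K)<s<n$. Cover $K$ by sets $K_k$, $k\ge k_0$, where $k_0$ is large and $K_k$ is a union of at most $2^{ks}$ dyadic cubes of side $2^{-k}$. For some $k$, the points $x\in X$ with $|\{\theta\in I:P(\theta,x)\in K_k\}|\ge k^{-2}$ have an image under $v$ of outer measure at least $k^{-2}$. Put $\delta=2^{-k}$ and select $\gtrsim k^{-2}\delta^{1-n}$ of these points with $\delta$-separated directions. Let $\mu$ give each of them mass $c\delta^{n-1}$, and let $G$ be the part of $P^{-1}(K_k)$ in the unit cube. Then
\begin{equation}\label{contra}
\nu(G)\gtrsim k^{-4},\qquad|\Pi(G)|_\delta\lesssim\delta^{-s}.
\end{equation}

We claim that \eqref{hyp} holds with $M\lesssim\delta^{-C\kappa}$, where $C$ depends only on $n$. Let $\sigma=\delta^\kappa$ and $B=B(z;\sigma,\rho,\delta)$. The double of $B$ is covered by the images of $O(1)$ small cubes under charts $\Phi$. All derivatives of $\Phi$ are bounded, since $D\Phi\,(\Phi^*Z_I)=Z_I\circ\Phi$ and the $\Phi^*Z_I$ span uniformly. Divide these cubes into $O(\sigma^{-n-1})$ cubes $q$ of side about $\sigma$. On $q$ the map $P\circ\Phi$ is within $O(\delta)$ of a polynomial map of degree $N$. A suitable $O(\delta)$-neighborhood $\Sigma_q$ of the image of $q$ under this polynomial is semialgebraic of bounded complexity. By \eqref{Xi} and \eqref{shadow}, $|\Sigma_q|\lesssim|B|/\rho$.

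If $(\theta,x)\in B$, then $(\theta',x)$ lies in the double of $B$ for $|\theta'-\theta|<\sigma$. So, for some $q$, the $\delta$-tube about $\ell_x$ has a fraction $\gtrsim\sigma^{n+2}$ of its measure in $\Sigma_q$. Summing \eqref{KR} over $q$, with $\epsilon=\kappa$, proves the claim. For small $\kappa$ and large $k_0$, Theorem \ref{main} now contradicts \eqref{contra}.

\section{Proof of Theorem \ref{main}}

Let $\beta=\epsilon/2$. We will choose a small $h>0$ and then a much smaller $\eta$ with $h/\eta$ an integer. In this section $C$ depends only on $m,n,\kappa,\epsilon$. The constants implied by $\lesssim$ and $O(\cdot)$ may depend also on $F,h,\eta$. We write $X\lessapprox Y$ if $X\le\delta^{-C\eta}Y$ for small $\delta$. Put
\[
\sigma_j=\delta^{\kappa+jh},\qquad\lambda=\delta^{Nh},\qquad\cR=\{\kappa,\kappa+\eta,\kappa+2\eta,\dots\}\cap[\kappa,1],
\]
and let $J$ be the first index with $\sigma_J\le\delta$.

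\subsection*{Passing to a uniform set}
Consider the dyadic $\delta$-cubes which meet $G$, and pigeonhole their $\nu$-measures. This gives $u>0$ and unions of dyadic $\delta$-cubes $E\subset[0,1)^n$ and $\Omega_0\subset[0,1)^m\times E$ with the following properties. Every cube of $\Omega_0$ meets $G$, every cube of $E$ has $\mu$-measure between $u\delta^n$ and $2u\delta^n$, and $u|\Omega_0|\gtrsim\delta^\eta/\log(1/\delta)$. In particular $u|E|\le1$.

We use three kinds of partitions of the unit cube. The partition $\cT$ consists of the preimages under $\Pi$ of the dyadic $\delta$-cubes. For $r\in\cR$, the partition $\cA_r$ divides the heights into intervals of length $\delta^r$. For $r\in\cR$ and $0\le j\le J+N$, take a maximal $1$-separated subset of the cube in the metric with weights $(\sigma_j,\delta^r,\delta)$, and let $\cQ_{j,r}$ be the corresponding Voronoi partition. Its cells have diameter at most $2$, and a set of bounded diameter meets $O(1)$ of them.

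These partitions and their common refinements are $O(1)$ in number, and each has $\delta^{-O(1)}$ atoms. There is a Borel set $\Omega\subset\Omega_0$ such that
\begin{equation}\label{dense}
|\Omega|\ge\delta^{2\eta}/u\ge\delta^{2\eta}|E|,
\end{equation}
such that each function $\Lambda(\cdot\,;\sigma_j,\delta^r,\delta)$ is constant on $\Omega$ up to a factor $2$, and such that for each partition $\cP$ the nonempty sets $\Omega\cap P$, $P\in\cP$, have the same measure up to a power of $\log(1/\delta)$. To find it, first pigeonhole to a set $\Omega_1$ on which the functions $\Lambda$ are essentially constant and on which, for each $\cP$, the atom containing a point meets $\Omega_0$ in measure between $m_\cP$ and $2m_\cP$. Then repeatedly delete any atom in which the remaining measure is below $c\,m_\cP|\Omega_1|/|\Omega_0|$. If $c$ is small, this removes at most half of $\Omega_1$.

Let $\#\cP$ be the number of atoms of $\cP$ which meet $\Omega$, and put
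\[
\langle\cP'|\cP\rangle=\#(\cP\vee\cP')/\#\cP .
\]
Up to logarithms, each nonempty $\Omega\cap P$ is divided by $\cP'$ into $\langle\cP'|\cP\rangle$ parts of equal measure. It follows that
\begin{equation}\label{mono}
\langle\cP'|\cP_1\rangle\lessapprox\langle\cP'|\cP_2\rangle\quad\text{if each atom of $\cP_1$ meets $O(1)$ atoms of $\cP_2$.}
\end{equation}

\subsection*{The scale along the fibers}
Fix $r\in\cR$ which minimizes $\delta^{\beta r}\langle\cA_r|\cT\rangle$, and put $\rho=\delta^r$. Comparison with the value at $\kappa$ gives
\begin{equation}\label{few}
\langle\cA_r|\cT\rangle\lesssim\delta^{-\kappa-\beta}.
\end{equation}
Comparison with $r'\ge r$ gives $\langle\cA_{r'}|\cT\vee\cA_r\rangle\ge\delta^{-\beta(r'-r)}$.

From now on $\dist_j$, $B_j(z)$, and $\cQ_j$ refer to the weights $(\sigma_j,\rho,\delta)$, and $\Lambda_j$ is the approximate value of $\Lambda$ on $\Omega$. For $j<J$, \eqref{tube} shows that each atom of $\cT\vee\cA_r$ meets $O(1)$ cells of $\cQ_j$. So by \eqref{mono}
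\begin{equation}\label{twoends}
\langle\cA_{r'}|\cQ_j\rangle\gtrapprox\delta^{-\beta(r'-r)},\qquad j<J,\quad r\le r'\in\cR .
\end{equation}

Define
\[
W_j=\Big|\bigcup_{z\in\Omega}B_j(z)\Big|\approx\Lambda_j\,\#\cQ_j .
\]
The main point is that these unions hardly shrink as $j$ increases:
\begin{equation}\label{key}
W_J\ge\delta^{Ch+C\eta/h}\,W_0 .
\end{equation}
Let us first see that \eqref{key} is enough. The cubes of $\Omega_0$ which meet a given cell of $\cQ_0$ lie in a ball of bounded radius. So \eqref{dense} and \eqref{hyp} give
\[
\delta^{2\eta}\le u|\Omega|\lesssim\#\cQ_0\,M\Lambda_0/\rho\approx MW_0/\rho .
\]
For the weights $(\sigma_J,\rho,\delta)$, every $Z_I$ other than $\rho V$ has Euclidean size $O(\delta)$. Thus $\Pi$ varies by $O(\delta)$ on $B_J(z)$, while the height varies by at most $2\rho$. With \eqref{few} this gives
\[
W_J\lesssim\rho\,\delta^d\,\#(\cT\vee\cA_r)\lesssim\rho\,\delta^{d-\kappa-\beta}\,|\Pi(G)|_\delta .
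\]
These two estimates and \eqref{key} prove the theorem, once $h$ and $\eta$ are chosen with $Ch+C\eta/h+2\eta<\epsilon/2$.

If $r+Nh>1$, then $\rho<\delta/\lambda$. In this case $W_0\lesssim\lambda^{-n}|E|$ and $W_J\ge|\Omega|$, so \eqref{key} follows from \eqref{dense}. We may therefore assume that $r+Nh\in\cR$. Let $\cA=\cA_{r+Nh}$, whose intervals have length $\lambda\rho$, and put
\[
q_j=\langle\cA|\cQ_j\rangle,\qquad\text{so that}\quad1\le q_j\lesssim\lambda^{-1}.
\]
We will prove
\begin{equation}\label{step}
W_{j+1}\gtrapprox(q_{j+N}/q_j)^{C_1}\,W_j,\qquad0\le j<J,
\end{equation}
with $C_1$ depending only on $m,n,\kappa,\epsilon$. The product of the ratios $q_{j+N}/q_j$ telescopes and is $\gtrsim\lambda^N=\delta^{N^2h}$. So \eqref{step} implies \eqref{key}.

\subsection*{A random walk in one cell}
Fix $j<J$. Let $Y=\rho V$, and let $H=(H_1,\dots,H_d)$ list the fields $\sigma_j\partial_{\theta_i}$ and $\delta\partial_{y_i}$. Tile $\bbR^d$ by boxes, each the product of a $\sigma_j$-cube in $\theta$ and a dyadic $\delta$-cube in $y$. A {\it plaque} is a set $P\times\{a\}$ with $P$ one of these boxes. For $z\in\Omega$ let $\Omega_z$ be the set of points of $\Omega$ lying in the same plaque and the same cell of $\cQ_j$ as $z$. Call $z$ {\it good} if $\Omega_z$ fills at least a fraction $\delta^{3\eta}$ of its plaque.

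Each plaque meets $O(1)$ cells, and the plaques which meet $\Omega$ lie in $[-1,2]^m\times E$. So by \eqref{dense} the points which are not good have measure $\lesssim\delta^{3\eta}|E|\le\delta^\eta|\Omega|$. Fix $Q\in\cQ_j$ such that they form a fraction $O(\delta^\eta)$ of $\Omega\cap Q$.

Let $L=d(2N-1)$. Choose $z_0$ uniformly in $\Omega\cap Q$, and for $i=1,\dots,L$ make two further choices:

(i) $z_i'$ is uniform in $\Omega\cap Q\cap Q'$, where $Q'\in\cQ_{j+N}$ contains $z_{i-1}$;

(ii) $z_i$ is uniform in $\Omega_{z_i'}$.

\noindent Both moves preserve the uniform distribution on $\Omega\cap Q$. So we can fix $z_0$, of height $a_0$, such that all the $z_i'$ are good with probability at least $1/2$. Choose $b_i$ so that $a_0+\rho b_i$ is uniform in the interval of $\cA$ containing the common height of $z_i'$ and $z_i$. Put $b_0=0$.

Let $\omega$ be the distribution that $b_i$ would have if $z_i'$ were uniform in $\Omega\cap Q$. It is supported in $[-3,3]$, and
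\begin{equation}\label{frostman}
\omega(I)\lessapprox|I|^\beta\quad\text{for every interval }I .
\end{equation}
For $\lambda\le|I|\le1$ this is \eqref{twoends}. For $|I|<\lambda$ it then follows because $\omega$ has constant density on each interval of a grid of mesh $\lambda$.

An interval of $\cA$ which meets $\Omega\cap Q$ contains a fraction $\gtrapprox1/q_j$ of that set. It contains a fraction $\lessapprox1/\langle\cA|\cQ_j\vee\cQ_{j+N}\rangle$ of $\Omega\cap Q\cap Q'$, and this is $\lessapprox1/q_{j+N}$ by \eqref{mono}. Therefore, conditionally on all the choices made before $z_i'$,
\begin{equation}\label{heights}
\text{the distribution of $b_i$ is }\lessapprox(q_j/q_{j+N})\,\omega .
\end{equation}

Next we compare the walk with a composition of flows. Let $\Phi$ be the chart of Theorem \ref{NSW} at $z_0$ for the weights $(R\sigma_j,R\rho,R\delta)$, where $R$ is a large constant. For small $\delta$ the bounds in that theorem do not depend on $R$. All the paths below start at $z_0$ and have $\dist_j$-length $O(1)$, so in the chart they stay within $O(1/R)$ of the origin. There $\dist_j$ is comparable to Euclidean distance, with constants depending on $R$, and the fields $Z_I$ are uniformly Lipschitz.

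We claim that there is a point $z_i''$, differing from $z_i'$ only by $O(\delta)$ in the $y$ variables, such that
\begin{equation}\label{slide}
\dist_j\big(z_i'',\,e^{(b_i-b_{i-1})Y}z_{i-1}\big)\lesssim\lambda .
\end{equation}
Join $z_{i-1}$ to $z_i'$ by a path $\zeta'=\sum c_IZ_I(\zeta)$ of cost at most $3$ for the weights $(\sigma_{j+N},\rho,\delta)$. The nonzero fields in this sum are of three types:
\begin{itemize}
\item the field $Y$;
\item those whose word contains some $\partial_{\theta_k}$, which have $\dist_j$-length at most $\sigma_{j+N}/\sigma_j=\lambda$;
\item the others, which have only $y$-components and have Euclidean size $O(\delta)$.
\end{itemize}
Delete the terms of the third type from the equation, and let $z_i''$ be the new endpoint. The coordinates $\theta$ and $a$ are unaffected. By Gronwall's inequality in the original coordinates, $y$ changes by $O(\delta)$. Now delete the terms of the second type as well. By Gronwall's inequality in the chart, the endpoint moves by $O(\lambda)$. It becomes $e^{sY}z_{i-1}$, where $\rho s$ is the height of $z_i'$ minus that of $z_{i-1}$. Since $s=b_i-b_{i-1}+O(\lambda)$, this proves \eqref{slide}. The conditions on $z_i''$ may be taken to be open, so we can choose it as a measurable function of $z_{i-1}$ and $z_i'$.

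Define $t_i\in\bbR^d$ by $z_i=e^{t_i\cdot H}z_i''$. Then $|t_i|\lesssim1$. If $z_i'$ is good, then conditionally on $z_i'$, $b_i$, and all earlier choices, $t_i$ has density at most $\delta^{-3\eta}$. Together with \eqref{heights} this shows that, on the event that every $z_i'$ is good,
\begin{equation}\label{law}
\text{the distribution of $(t,b)$ is }\lessapprox(q_j/q_{j+N})^L\,dt\,d\omega^L(b).
\end{equation}
For $|s|\le1$ put
\begin{equation}\label{Psi}
\Psi(t,b,s)=e^{(s-b_L)Y}e^{t_L\cdot H}e^{(b_L-b_{L-1})Y}\cdots e^{t_1\cdot H}e^{b_1Y}z_0 .
\end{equation}
By \eqref{slide} and the Lipschitz bounds for the flows in the chart,
\[
\dist_j\big(\Psi(t,b,s),\,e^{(s-b_L)Y}z_L\big)\lesssim\lambda .
\]
Words have at most $N$ letters, so $\dist_{j+1}\le\lambda^{-1}\dist_j$. Hence $\dist_{j+1}(\Psi,z_L)\lesssim1$. That is, $\Psi(t,b,s)$ always lies in a bounded $\dist_{j+1}$-neighborhood $\Sigma$ of $\Omega\cap Q$. By \eqref{law},
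\begin{equation}\label{large}
(dt\,d\omega^L\,ds)\big\{|t|\lesssim1,\ |s|\le1:\ \Psi(t,b,s)\in\Sigma\big\}\gtrapprox(q_{j+N}/q_j)^L .
\end{equation}

On the other hand
\[
|\Sigma|\lessapprox\langle\cQ_{j+1}|\cQ_j\rangle\,\Lambda_{j+1}\lesssim\Lambda_j\,W_{j+1}/W_j,
\]
and so $|\Phi^{-1}(\Sigma)|\lessapprox W_{j+1}/W_j$. We apply Lemma \ref{flows} below to the pullbacks of $RH$ and $RY$. Its determinant hypothesis holds by Theorem \ref{NSW}: among the $Z_I$ only $RY$ has an $a$-component, so it must occur in every nonzero determinant. In terms of these fields the parameters in \eqref{Psi} are $t/R$, $b/R$, and $s/R$, and we fix $R$ so large that they lie in the range allowed by the lemma. In view of \eqref{frostman}, the lemma shows that the left side of \eqref{large} is $\lessapprox(W_{j+1}/W_j)^c$, where $c=c(d,N,\beta)>0$. This gives \eqref{step} with $C_1=L/c$, and Theorem \ref{main} follows.

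\section{Two lemmas}

In both lemmas $0<\beta\le1\le\Gamma$ and $0<\epsilon_0\le1/2$. A measure $\omega$ on $[-\epsilon_0,\epsilon_0]$ is called {\it admissible} if $\omega(I)\le\Gamma|I|^\beta$ for all intervals $I$. Lebesgue measure is admissible. The first lemma is a sublevel set estimate of a familiar kind.

\begin{lemma}\label{sublevel}
Let $\omega_1,\dots,\omega_p$ be admissible. Suppose that $\|g\|_{C^{k+1}}\le A_0$ on $[-\epsilon_0,\epsilon_0]^p$, and that some partial derivative of $g$ of order $k$ has absolute value at least $1/A_0$ throughout this cube. Then for $0<\xi\le1$
\[
(\omega_1\times\dots\times\omega_p)\{|g|\le\xi\}\le C(A_0,k,p)\,\Gamma^p\,\xi^{(\beta/4)^k}.
\]
\end{lemma}

\begin{proof}
If $k=0$ the set is empty unless $\xi\ge1/A_0$, and the bound is trivial. Let $k\ge1$, let $\partial_i$ be a factor of the given derivative, and put $\xi'=\xi^{\beta/4}$. By induction, the set where $|\partial_ig|\le\xi'$ satisfies the required bound. Divide each line parallel to the $i$th axis into $O(1/\xi')$ intervals on which $\partial_ig$ varies by at most $\xi'/2$. If such an interval contains a point where $|\partial_ig|>\xi'$, it meets $\{|g|\le\xi\}$ in an interval of length at most $4\xi/\xi'$. So the rest of the set has measure $\lesssim\Gamma^p(\xi/\xi')^\beta/\xi'\le\Gamma^p\xi^{\beta/2}$.
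\end{proof}

The second lemma rests on the relation between brackets and Jacobians of iterated flows, as in \cite{CNSW}.

\begin{lemma}\label{flows}
Let $H_1,\dots,H_d,Y$ be smooth vector fields on the unit ball of $\bbR^{d+1}$. Suppose that $X_1,\dots,X_d$ are iterated brackets of these fields, of length at most $N$, with
\[
|\det(X_1,\dots,X_d,Y)(0)|\ge c_0>0 .
\]
Let $L=d(2N-1)$ and $p=(d+1)L+1$, and define $\Psi$ by \eqref{Psi} with $z_0=0$. There are $\epsilon_0$ and $C$, depending only on $d$, $N$, $c_0$, and bounds for the derivatives of the fields, and there is $c=c(d,N,\beta)>0$, such that
\[
(dt\,d\omega^L\,ds)\big\{(t,b,s)\in[-\epsilon_0,\epsilon_0]^p:\ \Psi(t,b,s)\in\Sigma\big\}\le C\,\Gamma^p\,|\Sigma|^c
\]
for every admissible $\omega$ and every Borel set $\Sigma$.
\end{lemma}

\begin{proof}
With $H^b=(e^{bY})^*H$ we have
\[
\Psi=e^{sY}e^{t_L\cdot H^{b_L}}\cdots e^{t_1\cdot H^{b_1}}(0),\qquad\partial_b^jH_i^b\big|_{b=0}=\ad_Y^jH_i .
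\]
None of the $X_k$ equals $Y$. Since $\ad_Y$ is a derivation, each $X_k$ is a bounded linear combination of fields
\begin{equation}\label{bracket}
\big[\ad_Y^{j_1}H_{i_1},\big[\ad_Y^{j_2}H_{i_2},\dots,\ad_Y^{j_q}H_{i_q}\big]\big],\qquad q+j_1+\dots+j_q\le N .
\end{equation}
After decreasing $c_0$ we may assume that each $X_k$ has this form.

Divide the $L$ pairs $(t_i,b_i)$ into $d$ consecutive blocks of $2N-1$. Suppose that $X_k$ is given by \eqref{bracket}, and write $T_l=H_{i_l}^{a_l}$, where $a_1,\dots,a_q$ are new variables. By restricting the parameters of the $k$th block to a linear subspace, we can make that block equal to
\[
e^{-v_1T_1}\cdots e^{-v_{q-1}T_{q-1}}\,e^{u_kT_q}\,e^{v_{q-1}T_{q-1}}\cdots e^{v_1T_1}.
\]
Here $u_k$ is one of the coordinates of $t$. Define, on the whole parameter space,
\[
\cJ=\det\big(\partial_{u_1}\Psi,\dots,\partial_{u_d}\Psi,\partial_s\Psi\big).
\]
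Restrict every block as above and set $u_1=\dots=u_d=s=0$. Then every block is the identity. The last column of the determinant becomes $Y(0)$, and the $k$th becomes
\[
\big((e^{v_1T_1})^*\cdots(e^{v_{q-1}T_{q-1}})^*T_q\big)(0).
\]
This column depends only on the variables of the $k$th block. Applying $\partial_{v_1}\cdots\partial_{v_{q-1}}\partial_{a_1}^{j_1}\cdots\partial_{a_q}^{j_q}$ to it at the origin gives $X_k(0)$. It follows that some partial derivative of $\cJ$ of order at most $dN$ has absolute value $\gtrsim1$ at the origin. If $\epsilon_0$ is small, the same is true throughout $[-\epsilon_0,\epsilon_0]^p$. By Lemma \ref{sublevel}, the set where $|\cJ|\le\xi$ has measure $\lesssim\Gamma^p\xi^{(\beta/4)^{dN}}$.

Now fix all the variables except $(u_1,\dots,u_d,s)$. Divide the range of these $d+1$ variables into $O(\xi^{-d-1})$ cubes whose side is a small multiple of $\xi$. On a cube which contains a point where $|\cJ|>\xi$, the map $\Psi$ is injective and has Jacobian at least $\xi/2$ in absolute value. So the set where $|\cJ|>\xi$ and $\Psi\in\Sigma$ has measure $\lesssim\Gamma^p\xi^{-d-2}|\Sigma|$. We may assume that $0<|\Sigma|\le1$, and then the choice $\xi=|\Sigma|^{1/(d+3)}$ finishes the proof.
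\end{proof}

\begin{thebibliography}{99}

\bibitem{C} M. Christ, {\it Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), 1033--1048.

\bibitem{CNSW} M. Christ, A. Nagel, E. M. Stein, and S. Wainger, {\it Singular and maximal Radon transforms: analysis and geometry}, Ann. of Math. {\bf 150} (1999), 489--577.

\bibitem{CSWZ} A. Cohen, P. Shmerkin, H. Wang, and D. Zakharov, {\it Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem{FO} K. F\"assler and T. Orponen, {\it On restricted families of projections in $\bbR^3$}, Proc. London Math. Soc. {\bf 109} (2014), 353--381.

\bibitem{FO2} K. F\"assler and T. Orponen, {\it Vertical projections in the Heisenberg group via cinematic functions and point-plate incidences}, Adv. Math. {\bf 431} (2023).

\bibitem{FO3} K. F\"assler and T. Orponen, {\it A note on Kakeya sets of horizontal and $SL(2)$ lines}, Bull. London Math. Soc. {\bf 55} (2023).

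\bibitem{G6} S. Gan, S. Guo, L. Guth, T. L. J. Harris, D. Maldague, and H. Wang, {\it On restricted projections to planes in $\bbR^3$}, Amer. J. Math. {\bf 148} (2026), 915--960.

\bibitem{GGW} S. Gan, S. Guo, and H. Wang, {\it A restricted projection problem for fractal sets in $\bbR^n$}, Camb. J. Math. {\bf 12} (2024), 535--561.

\bibitem{HKLO} S. Ham, H. Ko, S. Lee, and S. Oh, {\it Remarks on dimension of unions of curves}, Nonlinear Anal. {\bf 229} (2023).

\bibitem{H} T. L. J. Harris, {\it Improved bounds for restricted projection families via weighted Fourier restriction}, arXiv:1911.00615.

\bibitem{JO} S. Jeon and C. Oh, {\it Positive measure for restricted projections along smooth non-degenerate curves}, arXiv:2608.21822.

\bibitem{KR} N. H. Katz and K. M. Rogers, {\it On the polynomial Wolff axioms}, Geom. Funct. Anal. {\bf 28} (2018), 1706--1716.

\bibitem{KWZ} N. H. Katz, S. Wu, and J. Zahl, {\it Kakeya sets from lines in $SL_2$}, Ars Inven. Anal. (2023).

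\bibitem{L} J. Liu, {\it Restricted projections to hyperplanes in $\bbR^n$}, arXiv:2604.14662.

\bibitem{NSW} A. Nagel, E. M. Stein, and S. Wainger, {\it Balls and metrics defined by vector fields I: basic properties}, Acta Math. {\bf 155} (1985), 103--147.

\bibitem{OO} D. Oberlin and R. Oberlin, {\it Application of a Fourier restriction theorem to certain families of projections in $\bbR^3$}, J. Geom. Anal. {\bf 25} (2015), 1476--1491.

\bibitem{OV} T. Orponen and L. Venieri, {\it Improved bounds for restricted families of projections to planes in $\bbR^3$}, arXiv:1711.08934.

\bibitem{PS} Y. Peres and W. Schlag, {\it Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. {\bf 102} (2000), 193--251.

\bibitem{St} B. Street, {\it Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. {\bf 27} (2011), 645--732.

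\bibitem{TW} T. Tao and J. Wright, {\it $L^p$ improving bounds for averages along curves}, J. Amer. Math. Soc. {\bf 16} (2003), 605--638.

\bibitem{WZ} H. Wang and J. Zahl, {\it Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{W} T. Wolff, {\it An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana {\bf 11} (1995), 651--674.

\bibitem{Z} J. Zahl, {\it On maximal functions associated to families of curves in the plane}, Duke Math. J. {\bf 175} (2026).

\end{thebibliography}

\end{document}
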